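\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\cF{\mathcal F}\def\cD{\mathcal D}\def\cN{\mathcal N}\def\cL{\mathcal L}
\def\M{\overline{\mathcal M}}\def\db{\bar\partial}
\def\om{\omega}\def\si{\sigma}\def\Si{\Sigma}\def\La{\Lambda}\def\ep{\epsilon}\def\ka{\kappa}
\def\tp{\mathrm{top}}\def\vir{\mathrm{vir}}\def\el{\mathrm{el}}

\title{Integer counts of real curves in symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

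\begin{abstract}
Real Gromov--Witten invariants are rational numbers, defined when the moduli spaces of real maps can be oriented. We first orient these spaces, in all genera, under a weaker hypothesis than those used so far. We then prove the real Gopakumar--Vafa conjecture for compact symplectic sixfolds: in each class with $c_1=0$, the real BPS numbers are integers, vanish in large genus, and agree with the complex BPS numbers modulo~2.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $(X,\om)$ be a compact symplectic manifold of dimension $2n$, and let $\phi$ be an involution of $X$ with $\phi^*\om=-\om$. We write $X^\phi$ for the fixed locus and $\cJ$ for the space of smooth $\om$-tame almost complex structures $J$ with $\phi^*J=-J$. A map $u$ from a Riemann surface $\Si$ with an anti-holomorphic involution $\si$ is \textsf{real} if $u\circ\si=\phi\circ u$. A \textsf{Real bundle} is a complex vector bundle with an anti-linear involution covering the involution of the base.

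For $A\in H_2(X;\Z)$ and $h,l\ge0$, let $\M_{h,l}(X,A)^\phi$ be the moduli space of stable real $J$-holomorphic maps of class $A$ from connected genus $h$ domains with $l$ conjugate pairs of marked points. All topological types of $\si$ are allowed, and we omit $l$ when it is zero. This space has no virtual boundary, and its virtual dimension is
$$(1-h)(n-3)+c_1(A)+2l.$$
The main theorem of Farajzadeh Tehrani \cite[Theorem 1.7]{FT} orients it for $h=0$, assuming that $4|c_1(TX)$, that $K_X$ has a real square root, and that $X^\phi$ is spin. The resulting counts of real curves are rational numbers. In this paper we weaken the hypothesis, in all dimensions and genera. In dimension six we also strengthen the conclusion, by expressing the counts through integers.

\subsection{Orientations}

Georgieva and Zinger \cite{GZ1} extended the theorem of \cite{FT} to all genera using \emph{real orientations}. Georgieva and Ionel \cite{GI} relaxed these to \emph{twisted real orientations}; see also \cite{GZ2}. The latter, the weakest hypothesis known to us, is the case $W=0$ of the next definition.

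\begin{definition}\label{rro}
A \textsf{relative real orientation} on $(X,\om,\phi)$ consists of
\begin{enumerate}
\item a complex line bundle $\cL\to X$ and an isomorphism of Real bundles $\psi\colon\La_\C^\tp TX\to\cL\otimes\phi^*\bar\cL$, which in particular orients $X^\phi$;
\item an oriented real vector bundle $W\to X/\phi$;
\item a spin structure $\mathfrak s$ on the oriented bundle $TX^\phi\oplus(\cL^*\oplus W)|_{X^\phi}$.
\end{enumerate}
\end{definition}

Let $\db_\C$ be the standard Cauchy--Riemann operator on the invariant sections of the trivial Real line bundle over the domain.

\begin{theorem}\label{thm:or}
For all $h,l,A$, a relative real orientation determines an orientation of
\begin{equation}\label{line}
\La_\R^\tp T\M_{h,l}(X,A)^\phi\otimes(\det\db_\C)^{\otimes(n+1)},
\end{equation}
continuously in $J$. If $n$ is odd or $h=0$, it thus determines a virtual fundamental class of $\M_{h,l}(X,A)^\phi$.
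\end{theorem}

We prove this in Section~\ref{sec:or}. The proof is short: it combines the known case with the idea of relative spin structures \cite[Section 8.1]{FOOO}, applied to the pair $(X/\phi,X^\phi)$. Example~\ref{ex} shows that the hypothesis is strictly weaker. Signs are normalized so that a real orientation in the sense of \cite{GZ1} gives the invariants of that paper.

\subsection{Real BPS numbers}

Now let $n=3$, and let $\Gamma$ be the set of classes $A$ with $c_1(A)=0$ and $\om(A)>0$. For $A\in\Gamma$, Theorem~\ref{thm:or} defines
$$N_{h,A}^\phi=\#[\M_h(X,A)^\phi]^\vir\in\Q.$$
For a real Calabi--Yau threefold with the trivial square root of $K_X$, the numbers $N^\phi_{0,A}$ are those of \cite[Section 1.3]{FT}, up to sign conventions. Let $N_{h,A}$ be the ordinary Gromov--Witten invariants. The identities
\begin{align}
\sum_{A,h}N^\phi_{h,A}\lambda^{h-1}q^A&=\sum_{A,h}n^\phi_{h,A}\sum_{k\ge1\ \mathrm{odd}}\frac1k\Big(2\sinh\frac{k\lambda}2\Big)^{h-1}q^{kA},\label{RGV}\\
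\sum_{A,h}N_{h,A}\lambda^{2h-2}q^A&=\sum_{A,h}n_{h,A}\sum_{k\ge1}\frac1k\Big(2\sin\frac{k\lambda}2\Big)^{2h-2}q^{kA},\label{CGV}
\end{align}
with $A\in\Gamma$ and $h\ge0$, are triangular. They define rational numbers $n^\phi_{h,A}$ and $n_{h,A}$, the real and complex \textsf{BPS numbers}. The complex ones are integers by Ionel and Parker \cite{IP}, and vanish for large $h$ by Doan, Ionel and Walpuski \cite{DIW}. Our main result is the real counterpart, predicted by Walcher \cite{Wa}; see also \cite{BFM}.

\begin{theorem}\label{thm:main}
Let $(X,\om,\phi)$ be a compact real symplectic sixfold with a relative real orientation, and let $A\in\Gamma$. Then
\begin{enumerate}
\item $n^\phi_{h,A}\in\Z$ for all $h$;
\item $n^\phi_{h,A}=0$ for all sufficiently large $h$;
\item if $\phi_*A=-A$, then $n^\phi_{h,A}\equiv n_{h,A}\pmod 2$ for all $h$.
\end{enumerate}
\end{theorem}

This theorem is proved in Section~\ref{sec:proof}. It does not require $c_1(TX)=0$. In genus zero it gives
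$$N^\phi_{0,A}=\sum_{kA'=A,\ k\ \mathrm{odd}}k^{-2}\,n^\phi_{0,A'}.$$
Part (3) also produces real curves. If $\phi_*A=-A$ and $n_{h,A}$ is odd, then for every $J\in\cJ$ there is a real stable map of genus at most $h$ in a class $A'$ with $kA'=A$ for some odd $k$.

The closest earlier results are the following. Integrality in genus zero for real Calabi--Yau threefolds is due to Zamorzaev-Orleanschii \cite{Za}. Classes with $c_1(A)>0$, where multiple covers do not contribute, are treated by Niu and Zinger \cite{NZ}. Georgieva and Ionel \cite{GI} proved (1)--(3) for local curves, and their theorem is an essential input here. They also announced work on the compact case; see the introductions of \cite{GI,GZ2}. We have not seen that work and know of no publicly available proof. Numerical evidence for the quintic and the bicubic appears in \cite{Es}.

\subsection{Outline}

Part 1 contains the proof of Theorem~\ref{thm:or}. In Part 2 we show that an additive, deformation invariant count of real curves is determined by its values on certain elementary curves (Theorem~\ref{thm:gen}). The induction on area and the elementary models follow the cluster method of \cite{IP}. The use of cycles to avoid a genus bound is from \cite{DIW}. Considering all such counts at once is the point of view of Pardon \cite{Pa}.

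The real case has an additional difficulty. Along a generic path in $\cJ$, curves acquire real nodes, and conjugate curves meet on $X^\phi$, so they are not embedded and disjoint as in \cite{IP}. We avoid analyzing these events. Section~\ref{sec:spaces} shows that the space of curves remains totally disconnected, and that this is enough to localize the counts. The one bifurcation that we need is solved explicitly in Section~\ref{sec:elem}.

\part{Construction of real GW invariants}

\section{Proof of Theorem~\ref{thm:or}}\label{sec:or}

\subsection{The case $W=0$}

We start from the following result; see \cite[Theorem 1.3 and Section 5]{GZ1}, \cite[Appendix]{GI}, and \cite{GZ2}.

\begin{theorem}\label{thm:GZ}
A twisted real orientation $(\cL,\psi,\mathfrak s)$ on a real symplectic manifold, compact or not, orients \eqref{line} continuously in $J$. Changing $\mathfrak s$ by $\alpha\in H^1(X^\phi;\Z_2)$ multiplies the orientation at $u$ by $(-1)^{\langle\alpha,u_*[\Si^\si]\rangle}$.
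\end{theorem}

We recall the construction, since Section~\ref{sec:proof} needs it. After adding marked points, the top power of the tangent space is $\det D_u\otimes\La^\tp T\R\M_{h,l}$. Here $D_u$ is the linearized operator on invariant sections and $\R\M_{h,l}$ is the real Deligne--Mumford space. There is a unique homotopy class of Real trivializations of $u^*(TX\oplus\cL^*\oplus\phi^*\bar\cL^*)$ compatible with $\psi$ and $\mathfrak s$. It gives
\begin{equation}\label{recipe}
\det D_u\otimes\det\db_{u^*\cL^*}\cong(\det\db_\C)^{\otimes(n+2)}.
\end{equation}
The second factor on the left has its complex orientation, and the line $\La^\tp T\R\M_{h,l}\otimes\det\db_\C$ has an orientation that does not depend on the target. This orients \eqref{line}.

For the target $X$ we multiply this orientation by
\begin{equation}\label{norm}
(-1)^{r(r-1)/2},\qquad r=1-h-c_1(A)/2.
\end{equation}
When $\cL$ is Real, this replaces the complex orientation of $\det\db_{u^*\cL^*}$ by its orientation as the square of a real line \cite[Lemma 3.1]{GZ2}, and so recovers the convention of \cite{GZ1}. Without this factor, Theorem~\ref{thm:main} holds with $\sin$ in place of $\sinh$.

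\subsection{The general case}

Let $S$ be the image of a stable real map. It is a point or the image of a simple real map $v$ from a smooth, possibly disconnected, surface. If $v(z)\in X^\phi$, then $v(\si(z))=v(z)$. So $z$ is fixed by $\si$ or is one of the finitely many non-injective points of $v$ \cite[Appendix E]{MS}. Thus $S\cap X^\phi$ is a finite graph, and $w_2(W)$ vanishes on a neighborhood of it in $X^\phi$. Hence $S$ has an invariant open neighborhood $X'$ such that $W|_{X'^\phi}$ has a spin structure $\mathfrak t$.

The structures $\mathfrak s$ and $\mathfrak t$ determine a spin structure $\mathfrak s_{\mathfrak t}$ on $TX'^\phi\oplus\cL^*$. So Theorem~\ref{thm:GZ} and \eqref{norm} orient \eqref{line} over the open set of maps with image in $X'$. The obstruction to extending $\mathfrak t$ is a class
$$w_2(W,\mathfrak t)\in H^2(X'/\phi,X'^\phi;\Z_2).$$
A real map $u$ into $X'$ induces a map $(\Si/\si,\Si^\si)\to(X'/\phi,X'^\phi)$. Let $[u/\si]$ be the image of the mod 2 fundamental class; its boundary is $u_*[\Si^\si]$. This class is locally constant in $u$, because a nearby map is equivariantly homotopic to the composite of $u$ with a map collapsing the vanishing cycles. We multiply the orientation at $u$ by
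\begin{equation}\label{Wsign}
(-1)^{\langle w_2(W,\mathfrak t),[u/\si]\rangle}.
\end{equation}

Changing $\mathfrak t$ by $\alpha\in H^1(X'^\phi;\Z_2)$ changes $\mathfrak s_{\mathfrak t}$ by $\alpha$ and $w_2(W,\mathfrak t)$ by $\delta\alpha$. Each change contributes $(-1)^{\langle\alpha,u_*[\Si^\si]\rangle}$, so the product does not depend on $\mathfrak t$. It is also unchanged when $X'$ is shrunk. The local orientations therefore agree on overlaps, and they are continuous in $J$. Finally, $\det\db_\C$ is canonically trivial in genus zero, and its even powers are canonically oriented. \qed

\begin{example}\label{ex}
Let $M$ be a Hantzsche--Wendt manifold of dimension 5. It is closed, flat and orientable, and it has no spin$^c$ structure \cite{LPS}. Let $\pi\colon X\to M$ be the quotient of $T^*M$ by the bundle of lattices dual to the translation lattice, and let $\phi$ be $-1$ on the fibers. Then $TX=\pi^*TM\otimes\C$, and $X^\phi$ is a covering of $M$ containing the zero section.

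The trivial bundle $\cL$ and the pull-back $W$ of $TM$ give a relative real orientation, because $w_2(TM\oplus TM)=0$. A twisted real orientation would give a spin$^c$ structure on $M$, so none exists. Both statements persist for $X\times\P^3\times\P^3$, with the standard conjugation on the last two factors.
\end{example}

\part{Integrality in dimension six}

\section{Spaces of real curves}\label{sec:spaces}

From now on $n=3$. In this section and the next, the only hypothesis on $(X,\om,\phi)$ is that $X^\phi$ is orientable.

\subsection{Supports}

A \textsf{$J$-curve} is the image of a simple $J$-holomorphic map from a closed connected Riemann surface. It is real if it is $\phi$-invariant. A \textsf{cycle} is a nonzero finite sum of $J$-curves with positive integer multiplicities. It is real if $\phi$ permutes these curves preserving the multiplicities. Its \textsf{area} is the integral of $\om$. We use two results from \cite[Section 2.1]{DIW}.

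\begin{theorem}\label{thm:DIW}
Let $J_k\to J$ be tame structures, and let $Z_k$ be $J_k$-cycles of bounded area.
\begin{enumerate}
\item A subsequence converges as currents to a $J$-cycle $Z$, and the supports converge to the support of $Z$ in the Hausdorff metric.
\item If $Z$ is an embedded curve with multiplicity one, then so are the terms of this subsequence for large $k$. They converge to $Z$ in $C^1$, and hence smoothly by elliptic regularity.
\end{enumerate}
\end{theorem}

Let $\cK$ be the space of nonempty compact subsets of $X$, with the Hausdorff metric, modulo the action of $\phi$. It is a compact metric space. For $\La>0$, define
$$\cS_\La\subset\cT_\La\subset\cJ\times\cK$$
as follows. The set $\cT_\La$ consists of the pairs $(J,S)$ such that $S$ is connected and is the support of a $J$-cycle with $c_1=0$ and area less than $\La$. For $\cS_\La$ we require in addition that the cycle be real.

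Both sets are closed, by Theorem~\ref{thm:DIW}(1): the real homology class of a convergent sequence of cycles is eventually constant. For $\cF\subset\cJ\times\cK$, we write $\cF(J)\subset\cK$ for the fiber over $J$.

\subsection{Generic almost complex structures}

Let $C$ be an embedded real $J$-curve of genus $g$ with $c_1(C)=0$. Its normal bundle is Real, of rank 2 and degree $2g-2$. The normal Cauchy--Riemann operator $D$ commutes with the involution, and its restriction $D^+$ to invariant sections has index zero. We call $(J,C)$ \textsf{regular} if $D^+$ is invertible.

\begin{lemma}\label{lem:generic}
There is a dense subset $\cJ^*\subset\cJ$ with the following properties.
\begin{enumerate}
\item If $J\in\cJ^*$, every element of $\cT_\La(J)$ is a single embedded curve with $c_1=0$. The real ones are regular and form $\cS_\La(J)$.
\item Two elements of $\cJ^*$ in a connected open set $V\subset\cJ$ are joined by a path $J_t$ in $V$ such that $\cT_\La(J_t)$ is totally disconnected for every $t\in[0,1]$.
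\end{enumerate}
\end{lemma}

\begin{proof}
A \textsf{configuration} is an equivalence class of real $J$-holomorphic maps $v$ from a closed smooth, possibly disconnected, surface $(\Si,\si)$, such that $v$ is simple on each component and distinct components have distinct images. It has no automorphisms and is determined by its image. Every invariant finite union of $J$-curves is such an image. A \textsf{piece} is the restriction of $v$ to a $\si$-orbit of components.

The expected dimension of the moduli space of configurations is $c_1(v_*[\Si])$. This is congruent to $\langle w_1(X^\phi),v_*[\Si^\si]\rangle$ modulo 2, so it is even.

Injective points $z$ with $\si(z)\ne z$ are dense. At such a point $v(z)\neq\phi(v(z))$. A variation of $J$ supported near $v(z)$ therefore extends to a real variation supported near these two points. This doubles its pairing with an invariant element of the cokernel, as in \cite[Section 4]{FT}. The argument of \cite[Section 3.2]{MS} then shows that the universal moduli space of configurations is a Banach manifold.

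On this manifold we can vary the values of $v$ independently at finitely many points in distinct $\si$-orbits, and we can vary $dv$ at a zero of $dv$, subject only to the reality condition at fixed points. Indeed, take local solutions $\xi$ of $D_v\xi=0$ with the prescribed values or derivatives, cut them off, and symmetrize. We may arrange that $D_v\xi$ is supported in an invariant union of annuli consisting of injective points. It is then cancelled by a variation of $J$, which can be made real by averaging.

For configurations with $c_1=0$, the ways of failing to be an embedding thus have the following expected dimensions:
$$\begin{array}{ll}
\text{two fixed points have the same image}&2-3,\\
\text{a non-fixed point maps to }X^\phi&2-3,\\
\text{two non-fixed, non-conjugate points have the same image}&4-6,\\
dv\text{ vanishes at a fixed point}&1-3,\\
dv\text{ vanishes at a non-fixed point}&2-6.
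\end{array}$$
Let $\cJ^*$ be the set of $J$ for which all these problems, and all moduli spaces of configurations, are cut out transversely. It is dense by the Sard--Smale theorem and the usual passage to smooth structures.

For $J\in\cJ^*$ there are no pieces with $c_1<0$. So all components of a cycle with $c_1=0$ have $c_1=0$. Configurations with $c_1=0$ are embeddings and are cut out transversely. This proves (1).

For (2), choose a path in $V$ along which the parametrized moduli spaces of configurations are cut out transversely. There are again no pieces with $c_1<0$, since their expected dimension is at most $-2+1$. The configurations with $c_1=0$ form a second countable $1$-manifold $M$. Let $M_t$ be its fiber over $t$.

We claim that $M_t$ contains no arc. Otherwise some piece moves along the arc, so $M_t$ contains two disjoint arcs of one-piece configurations. Taking the union of one configuration from each arc gives a continuous injection of a square into $M$. This is impossible.

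Hence $M_t$ is a countable union of compact totally disconnected sets. So is the set $E_t\subset\cK$ of images of its elements, because the map to $\cK$ is continuous and injective. By the countable sum theorem \cite[Chapter II]{HW}, $E_t$ has dimension zero. The map $S\mapsto S\cup\phi(S)$ from $\cT_\La(J_t)$ to $E_t$ is continuous and finite-to-one. So every connected subset of $\cT_\La(J_t)$ is a point.
\end{proof}

\subsection{Local invariants}

Let $\cF\subset\cJ\times\cK$ be closed. A \textsf{block} of $\cF$ over $J$ is an open and closed subset of $\cF(J)$. An open set $U\subset\cK$ is \textsf{admissible} for $\cF$ at $J$ if $\partial U\cap\cF(J)=\emptyset$. This is an open condition on $J$, since $\cK$ is compact. The blocks over $J$ are exactly the sets $U\cap\cF(J)$ with $U$ admissible.

\begin{definition}
A \textsf{local invariant} of $\cF$ assigns to each block $O$ over each $J$ an element $I(J,O)$ of a fixed abelian group, so that
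\begin{enumerate}
\item $I(J,O\sqcup O')=I(J,O)+I(J,O')$;
\item for each open $U\subset\cK$, the function $J\mapsto I(J,U\cap\cF(J))$ is locally constant on the set where $U$ is admissible.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:descent}
Let $\cF'\subset\cF\subset\cT_\La$ be closed. If a local invariant $I$ of $\cF$ vanishes on all blocks disjoint from $\cF'$, then there is a local invariant $I'$ of $\cF'$ with
$$I(J,O)=I'(J,O\cap\cF'(J))\qquad\text{for all blocks $O$ of $\cF$.}$$
\end{lemma}

\begin{proof}
Suppose $U$ and $U_1$ are admissible for $\cF'$ at $J$ and cut out the same subset of $\cF'(J)$. Then the closure of their symmetric difference misses $\cF'(J)$. Hence
\begin{equation}\label{same}
U\cap\cF'(J')=U_1\cap\cF'(J')\qquad\text{for all $J'$ near $J$.}
\end{equation}

Call $J$ \textsf{thin} if $\cT_\La(J)$ is totally disconnected. Let $J$ be thin and let $U$ be admissible for $\cF'$ at $J$. In a totally disconnected compact metric space, disjoint closed sets are separated by an open and closed set. So there is a block $O$ of $\cF$ with $O\cap\cF'(J)=U\cap\cF'(J)$. Put $f_U(J)=I(J,O)$. Two choices of $O$ differ by blocks disjoint from $\cF'$, so $f_U(J)$ is well defined.

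Write $O=U_1\cap\cF(J)$ with $U_1$ admissible for $\cF$. By \eqref{same}, for thin $J'$ near $J$,
$$f_U(J')=I(J',U_1\cap\cF(J'))=f_U(J).$$
Thus $f_U$ is constant along paths of thin structures at which $U$ is admissible.

By Lemma~\ref{lem:generic}(2), $f_U$ is constant on $V\cap\cJ^*$ for every connected open set $V$ on which $U$ is admissible for $\cF'$. So $f_U|_{\cJ^*}$ extends uniquely to a locally constant function on the set where $U$ is admissible. We define $I'(J,U\cap\cF'(J))$ to be its value at $J$. By \eqref{same}, this depends only on the block. Additivity and the stated identity hold over $\cJ^*$, and hence everywhere by local constancy.
\end{proof}

\section{Reduction to elementary curves}\label{sec:elem}

\subsection{Structures near an embedded curve}\label{sec:near}

Let $C$ be an embedded real $J$-curve of genus $g$ with $c_1(C)=0$, and let $c=\phi|_C$. Choose an invariant complex complement $\cN$ of $TC$ in $TX|_C$. The exponential map of an invariant metric identifies a neighborhood of $C$ equivariantly with a neighborhood of the zero section of $\cN$. Let $\cD$ be the affine space of real-linear Cauchy--Riemann operators on $\cN$ commuting with the involution. Let $\cD^*\subset\cD$ consist of those $D$ with $D^+$ invertible.

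Fix a Real holomorphic structure $\db$ on $\cN$. A smooth equivariant fiber-preserving map $F\colon\cN\to\La^{0,1}T^*C\otimes\cN$, not necessarily linear, defines an operator $P(s)=\db s+F(s)$. It also defines a real almost complex structure on the total space of $\cN$. In local holomorphic coordinates, with $F=F(z,v)\,d\bar z$, this is
$$J_P(\dot z,\dot v)=\big(i\dot z,\ i\dot v+2iF(z,v)\,\overline{\dot z}\big).$$
A map into $\cN$ is a pair $(f,s)$, with $f$ a map to $C$ and $s$ a section of $f^*\cN$. It is $J_P$-holomorphic if and only if $f$ is holomorphic and $(f^*P)(s)=0$. In particular, the $J_P$-holomorphic graphs are the solutions of $P(s)=0$, and their normal operators are the linearizations of $P$.

Fix an $\om$-compatible $J_0\in\cJ$. The Cayley transform
$$J'\mapsto(J'+J_0)^{-1}(J'-J_0)$$
identifies the tame structures at each point with a ball in a vector space \cite{Au}. We use it to regard $\cJ$ as a convex set and to patch structures by invariant cutoff functions.

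If $F$ vanishes on the zero section, then $J_P=J$ at the points of $C$, so $J_P$ is tame near $C$. Patching it with $J$ gives $\hat J_P\in\cJ$, equal to $J_P$ near $C$. The same cutoff function works for all small perturbations of $F$.

Let $\cJ_C\subset\cJ$ be the convex set of structures equal to $J$ at the points of $C$. The normal operator of $C$ depends affinely on the first derivatives of $J'\in\cJ_C$ along $C$. It therefore defines an affine map
\begin{equation}\label{affine}
\cJ_C\longrightarrow\cD.
\end{equation}
This map is onto, since it takes $\hat J_D$ to $D$.

\subsection{Elementary curves}

Real bundles over $(C,c)$ are classified by their rank, their degree, and $w_1$ of their real part \cite{BHH}. The real part of $\cN$ is orientable because $X^\phi$ is. So there are a line bundle $\Theta$ of degree $g-1$ and isomorphisms of Real bundles
$$\cN\cong\Theta\oplus c^*\bar\Theta,\qquad \Theta\otimes c^*\bar\Theta\cong K_C.$$
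We can choose the holomorphic structure of $\Theta$ so that the second isomorphism is holomorphic. Indeed, for any choice the two operators on $K_C$ differ by an invariant $(0,1)$-form, and we correct $\db_\Theta$ by half of it.

We obtain a nondegenerate holomorphic Real symmetric form
$$\beta\colon\cN\otimes\cN\to K_C,\qquad\beta\big((v,w),(v',w')\big)=vw'+v'w.$$
The circle acts on $\cN$ with weights $(1,-1)$. This action preserves $\beta$ and commutes with the involution.

Choose a Hermitian metric on $\Theta$, and hence on $\cN$, linear in the first slot. Choose an area form $\mu$ on $C$ with $c^*\mu=-\mu$. Identifying $\La^{0,1}T^*C\otimes K_C$ with the complex $2$-forms, define an anti-linear map $B_\el\colon\cN\to\La^{0,1}T^*C\otimes\cN$ by
$$\beta(B_\el\xi,\eta)=i\langle\eta,\xi\rangle\,\mu.$$
Since $\overline{c^*(i\mu)}=i\mu$, the operator $D_\el=\db+B_\el$ lies in $\cD$. It commutes with the circle action. We call a pair $(J',C)$ \textsf{elementary} if $J'=J_{D_\el}$ near $C$ for some such choices. This is a real form of the elementary models of \cite{IP}.

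\begin{lemma}\label{lem:rigid}
If $f\colon\Si\to C$ is a nonconstant holomorphic map from a connected nodal curve, then $f^*D_\el$ is injective. In particular, $D_\el\in\cD^*$. If $(J',C)$ is elementary, then $C$ is the only $J'$-curve in some neighborhood of $C$.
\end{lemma}

\begin{proof}
Let $(f^*D_\el)\xi=0$. On a component where $f$ is nonconstant, use $df$ to regard $\beta(\xi,\xi)$ as a $(1,0)$-form. Then
$$d\,\beta(\xi,\xi)=2\beta(\db\xi,\xi)=-2i|\xi|^2f^*\mu,$$
so $\xi=0$ there by Stokes' theorem. On the other components $\xi$ is a holomorphic map to $\C^2$, hence constant. As $\Si$ is connected, $\xi=0$. The last claim follows because the fibers of $\cN$ contain no closed curves.
\end{proof}

Thus, if $(J,C)$ is elementary and $\om(C)<\La$, then $\{C\}$ is a block of both $\cS_\La$ and $\cT_\La$.

\begin{theorem}\label{thm:gen}
Let $I$ be a local invariant of $\cS_\La$. If $I(J,\{C\})=0$ for all elementary pairs with $\om(C)<\La$, then $I=0$.
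\end{theorem}

\subsection{Proof of Theorem~\ref{thm:gen}}

For $0<b\le\La$, let $\mathrm P(b)$ be the statement that $I$ vanishes on all blocks disjoint from $\cS_b$. The statement $\mathrm P(\La)$ is trivial. For each $J$, the set $\cS_b(J)$ is empty when $b$ is small. So it suffices to show that $\mathrm P(b)$ implies $\mathrm P(b/2)$.

Assume $\mathrm P(b)$, and let $I'$ be the local invariant of $\cS_b$ given by Lemma~\ref{lem:descent}. In the rest of the proof, $C$ is an embedded real curve with
$$c_1(C)=0,\qquad b/2\le\om(C)<b.$$

\smallskip\noindent\emph{Step 1: the contribution of a regular curve.}
Suppose $(J_k,S_k)\in\cS_b$ converges to $(J,C)$. Every limit of the corresponding cycles is a multiple of $C$ of area less than $b$, so it is $C$ itself. By Theorem~\ref{thm:DIW}(2):
\begin{itemize}
\item[$(*)$] all elements of $\cS_b$ close enough to $(J,C)$ are graphs of $C^1$-small invariant sections of $\cN$.
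\end{itemize}

Let $(J,C)$ be regular. By $(*)$ and the implicit function theorem, $C$ has a neighborhood $U\subset\cK$ such that, for $J'$ near $J$, the set $\cS_b(J')\cap\bar U$ is a single regular curve lying in $U$. Hence
$$m(J,C)=I'(J,\{C\})$$
is defined, and it is constant along paths of regular pairs.

We claim that $\mathrm P(b/2)$ follows once $m=0$. Let $O$ be a block disjoint from $\cS_{b/2}$. Write $O=U\cap\cS_\La(J)$ with $U$ admissible and $\bar U\cap\cS_{b/2}(J)=\emptyset$. These conditions are open, so we may assume $J\in\cJ^*$. By Lemma~\ref{lem:generic}(1), the compact set $O\cap\cS_b(J)$ consists of regular curves with area in $[b/2,b)$. They are isolated, so there are finitely many. Thus $I(J,O)$ is a finite sum of terms $m(J,C)$.

\smallskip\noindent\emph{Step 2: dependence on the normal operator.}
Fix a regular pair $(J,C)$ and use the notation of Section~\ref{sec:near}. The fibers of \eqref{affine} are convex. So for $J'\in\cJ_C$ with normal operator $D\in\cD^*$, the value $m(J',C)$ depends only on $D$. We denote it by $m(D)$.

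Segments in $\cD$ lift to segments in $\cJ_C$. Hence $m$ is constant along segments contained in $\cD^*$. By hypothesis, $m(D_\el)=0$.

\smallskip\noindent\emph{Step 3: crossing a wall.}
Suppose $D_0\in\cD$ and $\ker D_0^+=\R\ka$ with $\ka\neq0$. Using invariant metrics, let $\chi$ span the kernel of the adjoint of $D_0^+$. Let $B$ be an invariant zeroth order term with $\langle B\ka,\chi\rangle_{L^2}\neq0$. We claim that, for small $x>0$,
\begin{equation}\label{wall}
D_0\pm xB\in\cD^*\qquad\text{and}\qquad m(D_0+xB)=-m(D_0-xB).
\end{equation}
Changing the sign of $\chi$ if necessary, we assume $\langle B\ka,\chi\rangle_{L^2}>0$.

Fix $p>2$. Let $H$ be the space of invariant $W^{1,p}$ sections that are $L^2$-orthogonal to $\ka$. If $\zeta$ is invariant and $\langle\zeta,\chi\rangle_{L^2}\ne0$, then $(\xi,a)\mapsto D_0\xi+a\zeta$ is an isomorphism from $H\oplus\R$ onto the invariant $L^p$ sections. Thus
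\begin{equation}\label{est}
\|\xi\|_{1,p}+|a|\le \mathrm{const}\,\|D_0\xi+a\zeta\|_p.
\end{equation}

If $(D_0+xB)(a\ka+\xi)=0$ with $\xi\in H$, then \eqref{est} with $\zeta=B\ka$ gives
$$\|\xi\|_{1,p}+|xa|\le\mathrm{const}\,|x|\,\|\xi\|_{1,p}.$$
So $D_0+xB\in\cD^*$ for small $x\neq0$. This is uniform for $B$ in any segment on which $\langle B\ka,\chi\rangle_{L^2}>0$. By Step 2, it suffices to prove \eqref{wall} for one $B$ with this property.

Let $(\,\cdot\,,\cdot\,)$ be the pointwise real inner product on $\cN$. Define an equivariant quadratic map, and take $B$ to be its derivative at $\ka$:
$$Q(v)=(v,\ka)^2\chi,\qquad Bv=2(v,\ka)|\ka|^2\chi.$$
Then $B\ka=2Q(\ka)$. The zeros of $\ka$ and $\chi$ are isolated by the similarity principle, so
$$\langle Q(\ka),\chi\rangle_{L^2}=\int_C|\ka|^4|\chi|^2>0.$$

For small real $y$ and $\ep$, put
$$P_{y,\ep}(s)=D_0s+Q(s+y\ka)-\ep Q(\ka),\qquad J_{y,\ep}=\hat J_{P_{y,\ep}}.$$
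For invariant $s$, write $s+y\ka=x\ka+\xi$ with $\xi\in H$. The equation $P_{y,\ep}(s)=0$ becomes
$$D_0\xi+(x^2-\ep)Q(\ka)=-xB\xi-Q(\xi).$$
By \eqref{est},
$$\|\xi\|_{1,p}+|x^2-\ep|\le\mathrm{const}\,\big(|x|+\|\xi\|_{1,p}\big)\|\xi\|_{1,p}.$$
So the small invariant solutions are exactly those with $\xi=0$ and $x^2=\ep$. There are none for $\ep<0$. For $\ep\ge0$ they are $s=(\pm\sqrt\ep-y)\ka$. Their graphs $C^\pm_{y,\ep}$ have normal operators $D_0\pm\sqrt\ep B$, and are regular for $\ep>0$.

Apply $(*)$ at $(J_{0,0},C)$. There is a neighborhood $U$ of $C$ in $\cK$ such that, for all small $(y,\ep)$, the set $\cS_b(J_{y,\ep})\cap\bar U$ consists of these graphs and lies in $U$. Thus $U$ is admissible for all these structures. For small $\ep>0$ we obtain
$$m(J_{0,\ep},C^+_{0,\ep})+m(J_{0,\ep},C^-_{0,\ep})=I'(J_{0,-\ep},\emptyset)=0.$$

Now move $y$ from $0$ to $\pm\sqrt\ep$. The pairs $(J_{y,\ep},C^\pm_{y,\ep})$ form a path of regular pairs. At its end, the curve is $C$ and the structure lies in $\cJ_C$. Hence
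$$m(J_{0,\ep},C^\pm_{0,\ep})=m(D_0\pm\sqrt\ep B).$$
This proves \eqref{wall}.

\smallskip\noindent\emph{Step 4: a path to the elementary operator.}
Let $D\in\cD^*$. For $D'$ near $D$, put $D_t=(1-t)D'+tD_\el$. Consider the pairs $(t,\ka)$ with $t\in[0,1]$, $\ka$ invariant of unit norm, and $D_t\ka=0$. They form a compact set, on which $t\ne0,1$.

Let $(t,\ka)$ be such a pair, and let $\chi\ne0$ be in the kernel of the adjoint of $D_t^+$. Varying $D'$ by the term $(\,\cdot\,,\ka)\chi$ changes $\langle D_t\ka,\chi\rangle_{L^2}$ by $(1-t)\int|\ka|^2|\chi|^2>0$. By compactness, a finite-dimensional space of smooth variations of $D'$ makes the equation $D_t\ka=0$ transverse. By Sard's theorem, we can choose $D'$ arbitrarily close to $D$ so that the map
$$(\dot t,\dot\ka)\mapsto D_t^+\dot\ka+\dot t\,(D_\el-D')\ka$$
is onto at every solution.

At a solution, the cokernel of $D_t^+$ is then one-dimensional and is spanned by $(D_\el-D')\ka$. Since the index is zero, Step 3 applies with $D_0=D_t$ and $B=D_\el-D'$. So there are finitely many such $t$, and $m(D_t)$ changes sign at each of them. Therefore
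$$m(D)=m(D')=\pm m(D_\el)=0.$$
By Step 1, $\mathrm P(b/2)$ holds. \qed

\begin{remark}\label{rmk:complex}
Sections~\ref{sec:spaces} and~\ref{sec:elem} remain valid, with the same proofs, if the involution is dropped. Then $\cJ$ consists of all tame structures, $\cK$ is not divided by $\phi$, $\cS_\La=\cT_\La$, and $D^+=D$. The bundle $c^*\bar\Theta$ is replaced by $K_C\otimes\Theta^*$. In this form Theorem~\ref{thm:gen} is a restatement of the cluster method of \cite{IP,DIW}.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Local BPS numbers}

As in \cite{FT,GZ1,GI}, virtual classes are those of Kuranishi structures. We use three standard properties, whose complex versions are also used in \cite{IP,DIW}.
\begin{enumerate}
\item[(V1)] Open and closed subsets of a moduli space have virtual classes, and these are additive.
\item[(V2)] The virtual counts of the fibers of an open and closed subset of the moduli space over a path of $J$'s are all equal.
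\item[(V3)] Adding an oriented bundle to the obstruction bundles, with zero as the new component of the Kuranishi map, caps the virtual class with its Euler class.
\end{enumerate}

Fix $\La$, and consider only classes $A\in\Gamma$ with $\om(A)<\La$. The image of a stable map of class $A$ lies in $\cT_\La$, and it lies in $\cS_\La$ if the map is real. It depends continuously on the map.

A block $O$ of $\cS_\La$ therefore has virtual counts $N^\phi_{h,A}(J,O)$ of real maps with image in $O$. Likewise, a block of $\cT_\La$ has virtual counts $N_{h,A}(J,O)$ of all maps with image in $O$. Formulas \eqref{RGV} and \eqref{CGV} transform these linearly into numbers $n^\phi_{h,A}(J,O)$ and $n_{h,A}(J,O)$. By (V1) and (V2), these are local invariants of $\cS_\La$ and $\cT_\La$, respectively. On the full fibers they equal $n^\phi_{h,A}$ and $n_{h,A}$.

\subsection{The contribution of an elementary curve}

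Let $(C,c)$ be a connected genus $g$ surface with an anti-holomorphic involution, and let $\Theta$ be a holomorphic line bundle of degree $g-1$. A twisted orientation of $C$ is a Real trivialization of the determinant of $TC\oplus\Theta\oplus c^*\bar\Theta$, together with a compatible spin structure on the real part of this bundle. It orients $\M_h(C,d)^c$ by \eqref{recipe}, with $\cL^*=\Theta$ and without the factor \eqref{norm}. Put
$$R_{d,h}=\int_{[\M_h(C,d)^c]^\vir}c_\tp(-\mathrm{Ind}\,\db_\Theta).$$
Here the degree of the Chern class is the rank of $-\mathrm{Ind}\,\db_\Theta$, which is half of the virtual dimension.

Let $n^\C_{d,h}(g)$ be the numbers obtained by \eqref{CGV} from the connected local invariants of Bryan and Pandharipande \cite{BP},
$$\int_{[\M_h(C,d)]^\vir}e_{S^1}\big(-\mathrm{Ind}\,\db_{\Theta\oplus c^*\bar\Theta}\big),$$
where the circle acts with weights $(1,-1)$. They depend only on $d,h,g$, and they are integers \cite{IP}.

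\begin{theorem}[{Georgieva--Ionel \cite[Section 1 and Theorem 1.2]{GI}}]\label{thm:GI}
For the canonical twisted orientation,
$$\sum_{d,h}R_{d,h}\lambda^{h-1}q^d=\sum_{d,h}n^\R_{d,h}(g)\sum_{k\ \mathrm{odd}}\frac1k\Big(2\sinh\frac{k\lambda}2\Big)^{h-1}q^{kd}.$$
The numbers $n^\R_{d,h}(g)$ are integers. For each $d$ they vanish when $h$ is large, and $n^\R_{d,h}(g)\equiv n^\C_{d,h}(g)\pmod 2$. Any other twisted orientation replaces $q$ by $\pm q$.
\end{theorem}

\begin{lemma}\label{lem:elem}
Let $(J,C)$ be an elementary pair of genus $g$. If $A=d[C]$ with $d\geq1$, then
$$n^\phi_{h,A}(J,\{C\})=\pm n^\R_{d,h}(g),\qquad n_{h,A}(J,\{C\})=n^\C_{d,h}(g).$$
For all other $A$, both numbers vanish.
\end{lemma}

\begin{proof}
The stable maps with image $C$ are the stable maps $f$ to $C$. By Lemma~\ref{lem:rigid}, the cokernels of $f^*D_\el$ form an orbibundle $\mathrm{Ob}$ over $\M_h(C,d)$. The cokernels of $(f^*D_\el)^+$ form an orbibundle $\mathrm{Ob}^+$ over $\M_h(C,d)^c$.

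For nearby maps $(f',\xi)$ into $\cN$, the equation for $f'$ does not involve $\xi$, and the equation for $\xi$ is linear. Enlarge the obstruction space of a Kuranishi chart for maps to $C$ by a lift of $\mathrm{Ob}$, or of $\mathrm{Ob}^+$ in the real case. The thickened equation for $\xi$ then has only the zero solution. So we obtain a chart for maps to $X$ with the same underlying space. By (V3), the two contributions are the integrals of $e(\mathrm{Ob})$ and $e(\mathrm{Ob}^+)$.

The operators $\db+tB_\el$, $t\in[0,1]$, commute with the circle action and with the involution. Hence $\mathrm{Ob}$ equals $-\mathrm{Ind}\,\db_\cN$ as an oriented equivariant virtual bundle. Its rank is the virtual dimension, so the integral of $e(\mathrm{Ob})$ equals the equivariant integral above. This gives the complex statement.

In the real case, the circle action makes $\mathrm{Ob}^+$ a complex bundle. Projection to the first summand identifies the invariant sections of $f^*\cN$ with the sections of $f^*\Theta$, and the circle action with scalar multiplication. So $\mathrm{Ob}^+=-\mathrm{Ind}\,\db_\Theta$ in complex K-theory. With the complex orientation,
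$$e(\mathrm{Ob}^+)=c_\tp(-\mathrm{Ind}\,\db_\Theta).$$

It remains to compare orientations. Since $2\deg\cL|_C=c_1(C)=0$, we can trivialize $\cL|_C$. Choose a spin structure $\mathfrak t$ on $W$ over the real locus of a tubular neighborhood of $C$. Then $\psi$ and $\mathfrak s_{\mathfrak t}$ restrict to a twisted orientation $\mathfrak o$ of $C$, because
$$TX|_C=TC\oplus\Theta\oplus c^*\bar\Theta.$$

At a real cover $f$, the trivialization used in \eqref{recipe} for $X$ is the sum of the one determined by $\mathfrak o$ and the standard one of $\C^2$. The factor \eqref{norm} turns the complex orientation of $\det\db_{f^*\cL^*}$ into the canonical orientation of $(\det\db_\C)^{\otimes2}$. Cancelling this factor in \eqref{recipe} leaves
$$\det\db^+_{f^*TC}\otimes\det\db_{f^*\Theta}\cong(\det\db_\C)^{\otimes3},$$
which is the isomorphism that orients $\M_h(C,d)^c$ from $\mathfrak o$. The Deligne--Mumford factor is the same for both targets. The factor $\det\db_{f^*\Theta}$ has even real index, so reordering it introduces no sign.

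Finally, $[f/\si]=d\,[C/c]$, so \eqref{Wsign} has the form $(\pm1)^d$. Thus
$$N^\phi_{h,d[C]}(J,\{C\})=(\pm1)^dR_{d,h},$$
with a base sign independent of $d$ and $h$. Only odd $k$ occur in \eqref{RGV}, so replacing $q$ by $-q$ multiplies the degree $d$ BPS numbers by $(-1)^d$. The claim follows from Theorem~\ref{thm:GI}.
\end{proof}

\subsection{Integrality and finiteness}

Fix $A\in\Gamma$ and $\La>\om(A)$. The sequence $(n^\phi_{h,A}(J,O))_{h\ge0}$ defines a local invariant of $\cS_\La$ with values in
$$\Big(\prod_{h\ge0}\Q\Big)\Big/\Big(\bigoplus_{h\ge0}\Z\Big).$$
By Lemma~\ref{lem:elem} and Theorem~\ref{thm:GI}, it vanishes on elementary pairs. By Theorem~\ref{thm:gen}, it vanishes on every block. The block $O=\cS_\La(J)$ gives statements (1) and (2) of Theorem~\ref{thm:main}.

\subsection{Parity}

Apply the same argument without the involution, as in Remark~\ref{rmk:complex}, to $n_{h,A}$ with values in $\Q/\Z$. It shows that $n_{h,A}(J,O')$ is an integer for every open and closed set $O'$ of supports, whether or not $O'$ is $\phi$-invariant.

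Fix $h$, and assume $\phi_*A=-A$. Then $n_{h,A}$ modulo 2 is a local invariant of $\cT_\La$ with values in $\Z_2$. We claim that it vanishes on every block $O$ disjoint from $\cS_\La$.

As in Step 1 above, we may assume $J\in\cJ^*$. Let $\tilde O$ be the preimage of $O$ in the space of compact subsets of $X$. By Lemma~\ref{lem:generic}, $\tilde O$ is compact and totally disconnected, and $\phi$ acts freely on it. So $\tilde O=O'\sqcup\phi(O')$ for some open and closed set $O'$.

Compose a map with $\phi$ and conjugate the complex structure of its domain. This takes maps of class $A'$ with image in $O'$ to maps of class $-\phi_*A'$ with image in $\phi(O')$. It acts anti-linearly on the deformation theory, whose complex index is zero, so it preserves virtual counts. Therefore
$$n_{h,A}(J,O)=n_{h,A}(J,O')+n_{h,-\phi_*A}(J,O')=2n_{h,A}(J,O'),$$
which proves the claim.

By Lemma~\ref{lem:descent}, there is a $\Z_2$-valued local invariant $\bar n$ of $\cS_\La$ with
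$$n_{h,A}(J,O)\equiv\bar n(J,O\cap\cS_\La(J))\pmod 2$$
for all blocks $O$ of $\cT_\La$. For an elementary pair, $\{C\}$ is a block of both families. So the $\Z_2$-valued local invariant $n^\phi_{h,A}-\bar n$ vanishes on elementary pairs, by Lemma~\ref{lem:elem} and Theorem~\ref{thm:GI}. By Theorem~\ref{thm:gen}, it vanishes identically. Taking $O=\cT_\La(J)$ gives $n^\phi_{h,A}\equiv n_{h,A}\pmod2$, which is statement (3) of Theorem~\ref{thm:main}. \qed

\end{document}
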